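\documentclass[11pt]{amsart}
\usepackage[a4paper,text={14.5cm,24cm},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rat}{\dashrightarrow}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Amp}{Amp}
\DeclareMathOperator{\Jac}{Jac}

\numberwithin{equation}{section}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
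\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title[Volume forms with arbitrary poles]{The Sarkisov program for volume forms with arbitrary poles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give generators and relations for the volume preserving birational maps between Mori fibred Calabi--Yau pairs, in every dimension and with no condition on the singularities of the boundary. Both come from a contractible complex. As an application, for $n\ge 3$ the group of birational maps of affine $n$-space with constant Jacobian is a nontrivial amalgamated product, with its Jonqui\`eres subgroup as one factor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

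A \emph{Calabi--Yau pair} $(X,D)$ consists here of a normal complex projective variety $X$ and an effective $\Q$-divisor $D$ such that $K_X+D\sim_\Q 0$. No condition is put on the singularities of the pair or on the coefficients of $D$. The main case is that of a rational volume form without zeros on $X$, with divisor of poles $D$. A birational map between two pairs is \emph{volume preserving} if it identifies their forms up to a constant, and such maps from $(X,D)$ to itself form a group $\Bir(X,D)$. For instance, the Euclidean form $dx_1\wedge\dots\wedge dx_n$ has a pole of order $n+1$ along the hyperplane at infinity $H_\infty\subset\P^n$. The group $\Bir(\P^n,(n+1)H_\infty)$ consists of the birational maps of $\A^n$ with constant Jacobian, and contains all polynomial automorphisms.

On the plane, generators were found by Pan \cite{Pan} for a smooth cubic and by Blanc \cite{Blanc} for a triangle. Abboud, Blanc and Lamy \cite{ABL} recently obtained a presentation for the Euclidean form. In higher dimension the natural generators are the Sarkisov links between Mori fibre spaces. Corti and Kaloghiros \cite{CK} proved that volume preserving maps factor into volume preserving links, provided that the boundaries are reduced and the pairs are log canonical. As observed in \cite{ABL}, this leaves out the Euclidean form.

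Our main result removes these hypotheses, and also gives the relations. A pair $(X,D)$ is \emph{Mori fibred} if $X$ is given the structure of a $\Q$-factorial terminal Mori fibre space.

\begin{theoremA}\label{t:main}
Every volume preserving birational map between Mori fibred Calabi--Yau pairs is a composition of volume preserving Sarkisov links and isomorphisms of Mori fibred pairs. Every relation between these generators is a consequence of the trivial relations and of the volume preserving elementary relations.
\end{theoremA}

The terminology is recalled in \S\ref{ss:central}. The content of the first assertion is that the form acquires no zero on any of the intermediate varieties. The second assertion seems to be new in dimension at least three even for log canonical pairs.

We deduce Theorem~\ref{t:main} from a stronger statement. A \emph{central model} of $X$ is a terminal Fano fibration birational to $X$. Central models are partially ordered, and those of rank $1$, $2$ and $3$ correspond to Mori fibre spaces, links and elementary relations. Let $\cP$ be the set of central models on which the form has no zero, and $\cP^{(r)}$ the subset of those of rank at most $r$. The group $\Bir(X,D)$ acts on the simplicial complex $|\cP|$ whose simplices are the finite chains of $\cP$.

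\begin{theoremA}\label{t:contractible}
Let $(X,D)$ be a Calabi--Yau pair with $X$ uniruled. Then $|\cP|$ is contractible, and $|\cP^{(r)}|$ is $(r-2)$-connected for each $r\ge 1$.
\end{theoremA}

Without a form, the factorisation into links in all dimensions is due to Hacon and McKernan \cite{HM13}, and the description of the relations to Kaloghiros \cite{Kal} and to Blanc, Lamy and Zimmermann \cite{BLZ}. Central models were introduced by Shokurov (see \cite{SC}), and He \cite{He} proved that the complex of all central models is contractible.

We then return to the Euclidean form. Write $y=(x_2,\dots,x_n)$. The subgroup $J\subset\Bir(\P^n,(n+1)H_\infty)$ preserving the family of lines $y=\text{constant}$ consists of the Jonqui\`eres maps
\begin{equation}\label{e:jonq}
(x_1,y)\mapsto\left(\frac{\lambda x_1+u(y)}{\Jac(g)(y)},\,g(y)\right),\qquad \lambda\in\C^*,\ u\in\C(y),\ g\in\Bir(\A^{n-1}).
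\end{equation}
Let $J_k\subset J$ be the subgroup where $u$ has a pole of order at most $k$ along each non-uniruled irreducible hypersurface of $\A^{n-1}$.

\begin{theoremA}\label{t:amalgam}
For each $n\ge 3$ there is an integer $k_0\ge 0$ such that, for all $k\ge k_0$, we have a nontrivial amalgamated product
\[
\Bir(\P^n,(n+1)H_\infty)=G_k *_{J_k} J,
\]
where $G_k$ is a subgroup containing the affine group. Moreover, the group of birational maps of $\A^n$ with Jacobian $1$ surjects onto an infinite-dimensional complex vector space.
\end{theoremA}

The constant $k_0$ comes from Birkar's boundedness theorem, and we do not make it explicit. The use of that theorem to isolate links between conic bundles is taken from \cite{BLZ}, where the relevant invariant is a gonality. Here it is an order of pole. Actions on trees were obtained from Sarkisov relations in \cite{LZ}.

Let us explain the method and the plan. In \cite{CK}, the zeros of the form on a resolution are contracted by a minimal model program, and this is where log canonical singularities are needed. We leave the resolution uncontracted and correct its polarisations instead. The correction depends continuously on the polarisation, so that the contractibility of $|\cP|$ comes down to the convexity of the ample cone.

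Section~\ref{s:gen} contains the definitions, and shows how to separate the zeros of the form from its poles of order greater than one. The same kind of separation is the hypothesis of Hashizume's minimal model program along the log canonical locus \cite{Has}, which we do not use.

Section~\ref{s:classes} attaches a central model to each ample class. It is a variant of the geography of models of \cite{SC,HM13,BLZ,He}, and rests on \cite{BCHM}.

Section~\ref{s:zeros} constructs the correction. It uses the subadditivity of multiplier ideals \cite{DEL} to approximate an envelope uniformly, in the manner of Boucksom, Favre and Jonsson \cite{BFJ}.

Section~\ref{s:proofs} proves Theorems~\ref{t:contractible} and~\ref{t:main}, and Section~\ref{s:euclid} proves Theorem~\ref{t:amalgam}.

\section{Generalities}\label{s:gen}

We work over $\C$. We fix a Calabi--Yau pair $(X,D)$ of dimension $n$ with $X$ uniruled, an integer $m\ge1$, and a rational $m$-canonical form $\omega$ with divisor $-mD$.

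\subsection{Polar models and separated models}

A \emph{model} is a normal projective variety with a birational map to $X$. We identify a prime divisor $E$ on a model with its valuation $\ord_E$ of $\C(X)$, so that it makes sense to ask whether $E$ is a divisor on another model. Unless a model is specified, a prime divisor means any such valuation. If $\Gamma$ is an $\R$-Cartier divisor on a model, $\ord_E(\Gamma)$ is the coefficient of $E$ in a pullback of $\Gamma$. We put
\[
a(E)=\tfrac1m\ord_E(\omega).
\]
On each model $Y$ we have $K_Y\sim_\Q\sum_{E\subset Y}a(E)E$. We call $\sum_{E\subset Y,\ a(E)>0}a(E)E$ the \emph{divisor of zeros} on $Y$, and say that $Y$ is \emph{polar} if it is zero. A polar model is the same as a Calabi--Yau pair with a volume preserving birational map to $(X,D)$.

\begin{definition}
A smooth model $W$, with divisor of zeros $Z$, is \emph{separated} if every prime divisor $E$, on any model, satisfies
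\begin{equation}\label{e:sep}
\ord_E(Z)\le\max\{a(E),0\}.
\end{equation}
\end{definition}

\begin{lemma}\label{l:separated}
Every model is dominated by a separated model.
\end{lemma}

\begin{proof}
Start with a smooth model $W$ dominating the given one, on which the zeros and poles of $\omega$ lie in a reduced simple normal crossing divisor $B$. Put
\[
\Lambda=\sum\nolimits_{E\subset B}(a(E)+1)E=\Lambda^+-\Lambda^-,
\]
where $\Lambda^+$ and $\Lambda^-$ are effective without a common component. Then $m\Lambda$ is the divisor of $\omega$ as a section of $m(K_W+B)$. If we blow up a stratum of $B$ and replace $B$ with its reduced preimage, then $K_W+B$ and $\Lambda$ are replaced with their pullbacks. The monomial ideal $\cO_W(-m\Lambda^+)+\cO_W(-m\Lambda^-)$ becomes locally principal after finitely many such blowups \cite{Gow}. So we may assume that $\Lambda^+$ and $\Lambda^-$ are disjoint.

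Near the support of $Z$ we now have $\Lambda\ge Z+Z_{\mathrm{red}}$. For any prime divisor $E$, the number $a(E)+1-\ord_E(\Lambda)$ is the log discrepancy of $E$ for $(W,B)$, hence is nonnegative. If the centre of $E$ lies in $Z$, we get $a(E)+1\ge\ord_E(Z)+1$. Otherwise $\ord_E(Z)=0$.
\end{proof}

\subsection{Central models}\label{ss:central}

A \emph{fibration} $Y/S$ is a surjective morphism with connected fibres from a model $Y$ to a normal projective variety $S$, with $\dim S<n$. Its \emph{base field} $\C(S)$ is algebraically closed in $\C(X)$.

\begin{definition}
A \emph{central model} is a fibration $Y/S$ such that $Y$ is terminal and $-K_Y$ is ample over $S$. Its \emph{rank} is $\rho(T/S)$, where $T\to Y$ is a small $\Q$-factorialisation. We write $Y'/S'\le Y/S$ if every prime divisor of $Y'$ is a divisor on $Y$, and $Y'\rat S$ is the composition of $Y'\to S'$ with a morphism $S'\to S$.
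\end{definition}

Central models are taken up to isomorphisms compatible with the maps to $X$. The relation $\le$ is then a partial order, because a small birational map over $S$ between two varieties with relatively ample anticanonical divisor is an isomorphism. The rank is increasing. The set $\cP$ of polar central models is a \emph{lower set}: whenever it contains an element, it contains all smaller ones.

\begin{lemma}\label{l:low_rank}
The central models of rank $1$ are the Mori fibre spaces. A central model of rank $2$ lies above exactly two of them, and the map between these two is a Sarkisov link. The elements of rank $1$ and $2$ below a central model of rank $3$ are the vertices and the edges of a polygon.
\end{lemma}

\begin{proof}
This is proved in \cite[\S3 and Proposition 4.3]{BLZ} for the rank $r$ fibrations $T/S$ of that paper. We check that these are the $\Q$-factorial fibrations related by a small map over $S$ to a central model of rank $r$. Apart from conditions that hold for all fibrations of Fano type, such as being a relative Mori dream space, the definition asks that $-K_T$ be big over $S$ and that all minimal model programs over $S$ have terminal outputs.

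If this holds, no step of such a program contracts a divisor along a ray on which the canonical class is nonnegative. The relative anticanonical model is therefore small and terminal. Conversely, let $Y/S$ be a central model and $Y\rat T'$ a birational contraction over $S$, with $T'$ being $\Q$-factorial. As $-K_Y$ is relatively ample, the negativity lemma shows that the difference of the pullbacks of $K_Y$ and $K_{T'}$ to a common resolution is effective and contains each contracted divisor. So $T'$ is terminal.
\end{proof}

As in \cite{BLZ}, Sarkisov links are understood to come from a model of rank $2$, and the relation read around a polygon is called an \emph{elementary relation}. A link or an elementary relation is \emph{volume preserving} if its central model is polar. All the $n$-dimensional varieties involved are then Calabi--Yau pairs, and all the maps between them are volume preserving. The \emph{trivial relations} are those that compose an isomorphism with a generator, or cancel a link with its inverse.

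\subsection{Asymptotic orders of vanishing}

Let $W$ be a smooth model, $N^1(W)$ its real N\'eron--Severi space and $E$ a prime divisor. For a big class $N$, let $\sigma_E(N)$ be the infimum of $\ord_E(\Gamma)$ over the effective $\R$-divisors $\Gamma$ of class $N$. For a pseudoeffective class, put $\sigma_E(N)=\lim_{\varepsilon\to0^+}\sigma_E(N+\varepsilon A)$ with $A$ ample. We use the following facts from \cite[Chapter III]{Nak}.
\begin{itemize}
\item[(S1)] The function $\sigma_E$ is homogeneous, subadditive, lower semicontinuous and invariant under pullback. It vanishes on nef classes, and $\sigma_E(\Gamma)\le\ord_E(\Gamma)$ if $\Gamma$ is effective.
\item[(S2)] Let $q\colon W\to T$ be a morphism of models, $N$ a pseudoeffective $\R$-Cartier class on $T$, and $U$ an effective $q$-exceptional $\R$-divisor. Then $\sigma_E(q^*N+U)=\sigma_E(q^*N)+\ord_E(U)$.
\item[(S3)] If $N$ is a big Cartier divisor and $\mathfrak b_j$ is the base ideal of $|jN|$, then $\sigma_E(N)=\lim_j \ord_E(\mathfrak b_j)/j$.
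\end{itemize}

\section{From divisor classes to central models}\label{s:classes}

In this section $W$ is a smooth model. We denote by $\cN(W)\subset N^1(W)$ the set of nef and big classes, with the induced topology, and by $\Amp(W)$ the ample cone.

\subsection{Adjoint classes}

As $W$ is uniruled, $K_W$ is not pseudoeffective. For $M\in\cN(W)$, let $\tau(M)>0$ be the least $t$ such that $K_W+tM$ is pseudoeffective. It is the only $t$ for which this class is pseudoeffective and not big. The function $\tau$ is continuous, since $1/\tau(M)=\sup\{s\mid M+sK_W\text{ is pseudoeffective}\}$ is concave on the open cone of big classes. We put
\[
\Theta(M)=K_W+\tau(M)M,\qquad
\Sigma(M)=\{E\subset W\mid \sigma_E(\Theta(M))=0\}.
\]

\begin{lemma}\label{l:decomposition}
Let $M\in\cN(W)$ and $t>0$. Then $t=\tau(M)$ if and only if we can write
\begin{equation}\label{e:dec}
p^*(K_W+tM)\equiv q^*\pi^*H+U,
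\end{equation}
where $p\colon\widetilde W\to W$ and $q\colon\widetilde W\to T$ are morphisms of models, $\widetilde W$ is smooth, $\pi\colon T\to S$ is a fibration, $H$ is an ample $\R$-divisor on $S$, and $U$ is effective and $q$-exceptional.

In this case $\Sigma(M)$ is the set of prime divisors of $W$ that do not appear in $U$, and the map $W\rat S$ depends only on $M$. We write $S=S(M)$. One can take for $T$ a minimal model of $\Theta(M)$, and its prime divisors are then exactly the elements of $\Sigma(M)$.
\end{lemma}

\begin{proof}
The right hand side of \eqref{e:dec} is pseudoeffective and not big, so \eqref{e:dec} forces $t=\tau(M)$. Conversely, $\tau(M)M$ is the class of a big boundary $\Delta$ such that $(W,\Delta)$ is klt. By \cite[Theorem 1.2 and Corollary 3.9.2]{BCHM}, this pair has a $\Q$-factorial minimal model $T$ on which the log canonical divisor is semiample. This gives \eqref{e:dec}, with $U$ containing every divisor contracted by $W\rat T$.

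In any expression \eqref{e:dec}, we have $\ord_E(U)=\sigma_E(\Theta(M))$ for all $E$, by (S2). This identifies $\Sigma(M)$. It also shows that two such expressions give the same class $q^*\pi^*H$ on a common resolution. The morphism to $S$ is determined by the curves on which this class vanishes.
\end{proof}

\begin{definition}
A class $M\in\cN(W)$ is \emph{polar} if $a(E)\le0$ for all $E\in\Sigma(M)$. It is \emph{below} a central model $Y/S$ if every element of $\Sigma(M)$ is a divisor on $Y$, and $W\rat S$ factors through a morphism $S(M)\to S$.
\end{definition}

\begin{lemma}\label{l:open}
The following conditions on $M$ are open in $\cN(W)$: being polar, being below a given central model, and satisfying $\C(S(M))=L$ for a given subfield $L\subset\C(X)$ of transcendence degree $n-1$.
\end{lemma}

\begin{proof}
It suffices to show that, for $M'$ close to $M$, we have $\Sigma(M')\subset\Sigma(M)$ and a morphism $S(M')\to S(M)$ compatible with the maps from $W$. Only finitely many prime divisors of $W$ are outside $\Sigma(M)$, so the inclusion follows from the continuity of $\Theta$ and from (S1).

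Write $\tau(M)M\equiv A+\Gamma+\sum h_iH_i$ as a klt boundary, where $A\ge0$ is an ample $\Q$-divisor, $\Gamma\ge0$, the $H_i$ are general very ample divisors spanning $N^1(W)$, and $h_i>0$. All nearby classes are obtained by varying the $h_i$. By \cite[Theorem 3.3(1),(2)]{HM13}, the boundaries of this family with pseudoeffective adjoint class fall into finitely many sets according to their ample model. Moreover, if a boundary lies in the closure of one of these sets, its ample model receives a morphism from the ample model of that set. Every boundary of the family close enough to the initial one, with pseudoeffective adjoint class, lies in a set whose closure contains the initial one. This gives the morphism.
\end{proof}

\begin{lemma}\label{l:no_change}
Let $M\in\cN(W)$, let $\mu\colon W'\to W$ be a morphism of smooth models, and let $R$ be an effective $\R$-divisor on $W'$ with no component in $\Sigma(M)$. If $M'=\mu^*M+R$ is nef, then $\Sigma(M')=\Sigma(M)$ and $S(M')=S(M)$.
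\end{lemma}

\begin{proof}
Take \eqref{e:dec} with $t=\tau(M)$, with $T$ a minimal model, and with $p=\mu p'$. Then
\[
p'^*(K_{W'}+tM')\equiv q^*\pi^*H+U',\qquad U'=U+p'^*(K_{W'/W}+tR).
\]
The divisor $U'$ is effective and has no component in $\Sigma(M)$, so it is $q$-exceptional. It contains all prime divisors of $W'$ outside $\Sigma(M)$. We conclude by Lemma~\ref{l:decomposition}.
\end{proof}

The next lemma is only needed for Theorem~\ref{t:amalgam}.

\begin{lemma}\label{l:conic}
Let $W/S_0$ be a fibration whose general fibre $C$ is a curve, and let $H_0$ be the pullback of a very ample divisor of $S_0$. For $M\in\cN(W)$ and $t>0$, the following are equivalent:
\begin{enumerate}
\item $\tau(M)=t$ and $\C(S(M))=\C(S_0)$;
\item $(K_W+tM)\cdot C=0$, and $K_W+tM-\varepsilon H_0$ is pseudoeffective for some $\varepsilon>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume (1) and write \eqref{e:dec}. The generic fibres of $\widetilde W$ and $T$ over $\C(S_0)$ are the same normal curve, so $U$ misses a general fibre. Since $H$ is big on a common resolution of $S(M)$ and $S_0$, we get (2).

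Assume (2). Then $K_W+tM$ is pseudoeffective and not big, so $t=\tau(M)$. On a minimal model $T$, the class $\pi^*H-\varepsilon H_{0,T}$ is pseudoeffective, where $H_{0,T}$ is the pushforward of $H_0$. General complete intersection curves in general fibres of $\pi$ therefore have nonpositive degree on $H_{0,T}$. They avoid the indeterminacy locus of $T\rat S_0$, so this map contracts them, and hence contracts the general fibres of $\pi$. Thus $\C(S_0)\subset\C(S(M))$, and equality holds because $\dim S(M)\le n-1$.
\end{proof}

\subsection{The central model of an ample class}

\begin{proposition}\label{p:Phi}
For each $M\in\Amp(W)$ there is a unique central model $\Phi(M)=Y/S$ such that $S=S(M)$ and the set of prime divisors of $Y$ is $\Sigma(M)$. If $\Phi(M)$ has rank $r$, then $M$ lies in a rational linear subspace of $N^1(W)$ of codimension $r-1$.
\end{proposition}

\begin{proof}
Uniqueness is the antisymmetry of the order. Put $t=\tau(M)$, represent $M$ by an $\R$-divisor, and take $T/S$ as in Lemma~\ref{l:decomposition}, with $T$ a minimal model. Denoting pushforwards by subscripts, we have $K_T+tM_T\sim_\R\pi^*H$. The class $tM_T$ is that of a big klt boundary, so $T$ is of Fano type over $S$, and is a relative Mori dream space \cite[Corollary 1.3.2]{BCHM}.

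The pushforward $N^1(W)\to N^1(T/S)$ is surjective, hence open, and sends ample classes to movable classes. So $-K_T$ is in the interior of the movable cone of $T/S$, and its relative ample model $T\rat Y$ is small. It remains to see that $Y$ is terminal.

We may assume that there is a morphism $q'\colon\widetilde W\to Y$. The divisors $K_Y$ and $K_Y+tM_Y$ are $\R$-Cartier, and $p^*(K_W+tM)=q'^*(K_Y+tM_Y)+U$. As $p^*M$ is nef, the negativity lemma gives $q'^*M_Y\ge p^*M$. Hence
\[
p^*K_W-q'^*K_Y\ge U.
\]
A prime divisor exceptional over $Y$ is either exceptional over the smooth variety $W$, or a component of $U$. In both cases its discrepancy over $Y$ is positive.

Finally, $M$ is in the kernel of the surjection $N^1(W)\to N^1(T/S)/\R K_T$. This map is defined over $\Q$, and its target has dimension $r-1$.
\end{proof}

In the other direction, a finite set $Q$ of central models can be represented by divisor classes. Let $\Delta_Q$ be the simplex of all $b=(b_\xi)_{\xi\in Q}$ with $b_\xi\ge0$ and $\sum b_\xi=1$. The complex $|Q|$ is the union of the faces of $\Delta_Q$ spanned by chains. Assume that $W$ dominates $Y_\xi$ for each $\xi=Y_\xi/S_\xi$ in $Q$. Choose an ample divisor $H_\xi$ on $S_\xi$ such that $-K_{Y_\xi}+H_\xi$ is ample, where pullbacks are omitted from the notation, and put
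\begin{equation}\label{e:Mb}
M(b)=\sum\nolimits_\xi b_\xi(-K_{Y_\xi}+H_\xi)\in\cN(W).
\end{equation}
We then have
\begin{equation}\label{e:KMb}
K_W+M(b)=\sum\nolimits_\xi b_\xi H_\xi+\sum\nolimits_\xi b_\xi K_{W/Y_\xi}.
\end{equation}

\begin{lemma}\label{l:chain}
If $b$ lies in the face spanned by a chain with largest element $\xi_1$, then $M(b)$ is below $\xi_1$.
\end{lemma}

\begin{proof}
Let $\xi_0\le\xi_1$ be the least element with $b_{\xi_0}>0$. The first sum in \eqref{e:KMb} is the pullback of an ample divisor on $S_{\xi_0}$. As $Y_\xi$ is terminal, $K_{W/Y_\xi}$ is effective, and its components are all the divisors contracted by $W\to Y_\xi$. So the components of the second sum are exactly the divisors contracted by $W\to Y_{\xi_0}$. By Lemma~\ref{l:decomposition}, $M(b)$ is below $\xi_0$, hence below $\xi_1$.
\end{proof}

\section{Removing the zeros of the form}\label{s:zeros}

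A convex combination of polar classes has no reason to be polar. In this section we show how to correct this, continuously in the class.

\begin{proposition}\label{p:correction}
Let $W$ be a separated model dominating $X$, with divisor of zeros $Z$, and let $\cK\subset\Amp(W)$ be compact. There exist a morphism of smooth models $\mu\colon W'\to W$ and effective $\R$-divisors $R(M)$ supported in $\mu^{-1}(Z)$, depending smoothly on $M$ in a neighbourhood of $\cK$, such that
\[
\mu^*M+R(M)
\]
is nef, big and polar for each $M\in\cK$.
\end{proposition}

We keep $W$ and $Z$ fixed in this section. For $M\in\Amp(W)$ and any prime divisor $E$, put
\[
e_E(M)=\sup_{s\ge0}\ \bigl(s\ord_E(Z)-\sigma_E(M+sZ)\bigr)\ \ge0.
\]
This measures the order of pole along $E$ of the sections of $M$ that are regular outside $Z$. By (S1), $e_E$ is homogeneous, and does not decrease when we add an ample class to $M$. The divisor $R(M)$ will approximate all the numbers $e_E(M)$ at once.

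\begin{lemma}\label{l:s0}
For each compact set $\cK'\subset\Amp(W)$ there is an integer $s_0\ge1$ such that, for all $M\in\cK'$ and all $E$, the supremum defining $e_E(M)$ is attained at $s=s_0$. In particular $e_E(M)\le s_0\ord_E(Z)$.
\end{lemma}

\begin{proof}
By (S1), the function $s\mapsto s\ord_E(Z)-\sigma_E(M+sZ)$ is nondecreasing. As $X$ is polar, $Z$ is exceptional for $\nu\colon W\to X$. Choose a class $M_+$ such that $M_+-M$ is ample for all $M\in\cK'$, and an ample divisor $H$ on $X$ such that $\nu^*H-M_+$ is the class of an effective $\R$-divisor $\Gamma$. For each component $Z_i$ of $Z$, (S2) and (S1) give
\[
s\ord_{Z_i}(Z)=\sigma_{Z_i}(\nu^*H+sZ)\le\sigma_{Z_i}(M+sZ)+\ord_{Z_i}(\Gamma).
\]
Take $s_0$ such that $\ord_{Z_i}(\Gamma)\le s_0\ord_{Z_i}(Z)$ for all $i$. For $s\ge s_0$, every effective $\R$-divisor of class $M+sZ$ then contains $(s-s_0)Z$. Hence $\sigma_E(M+sZ)=\sigma_E(M+s_0Z)+(s-s_0)\ord_E(Z)$ for all $E$, and the function is constant for $s\ge s_0$.
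\end{proof}

\begin{lemma}\label{l:approx}
Let $M_0\in\Amp(W)$ be rational and let $0<\eta<1$. There exist a morphism of smooth models $\mu\colon W'\to W$ and an effective $\Q$-divisor $R_0$ supported in $\mu^{-1}(Z)$, such that $\mu^*M_0+R_0$ is nef and
\[
\ord_E(R_0)\ge(1-\eta)\,e_E(M_0)
\]
for every prime divisor $E$, on any model.
\end{lemma}

\begin{proof}
Take $s_0$ as in Lemma~\ref{l:s0} for $\{M_0\}$. Choose $d\ge1$ such that $dM_0$ is the class of a very ample divisor $A$ and $Z_1=ds_0Z$ is integral. Put $N=A+Z_1$. Let $\mathfrak b_j$ be the base ideal of $|jN|$, and $\cJ_j=\cJ(\|jN\|)$ the asymptotic multiplier ideal. Fix an integer $c>0$ such that $(c-n)A-K_W$ is ample. For all $j,l\ge1$ we have
\[
\mathfrak b_j\subset\cJ_j,\qquad \cJ_{jl}\subset\cJ_j^{\,l},\qquad \cO_W(cA+jN)\otimes\cJ_j\text{ is globally generated};
\]
see \cite[Theorem 11.1.8, Corollaries 11.2.4 and 11.2.13]{Laz}.

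Let $\mu$ be a log resolution of $\cJ_j$, and write $\cJ_j\cO_{W'}=\cO_{W'}(-F_j)$. As $|jA|$ has no base point, $\cO_W(-jZ_1)\subset\mathfrak b_j$, so $0\le F_j\le j\mu^*Z_1$. The inclusions $\mathfrak b_{jl}\subset\cJ_j^{\,l}$ and (S3) give $\ord_E(F_j)\le j\sigma_E(N)$ for all $E$. Put
\[
R_0=\frac{j\mu^*Z_1-F_j}{d(j+c)}.
\]
This divisor is effective and supported in $\mu^{-1}(Z)$. The class $\mu^*M_0+R_0$ is a positive multiple of $\mu^*(cA+jN)-F_j$, hence is nef. Finally,
\[
\ord_E(R_0)\ge\frac{j}{j+c}\bigl(s_0\ord_E(Z)-\sigma_E(M_0+s_0Z)\bigr)=\frac{j}{j+c}\,e_E(M_0).
\]
It suffices to take $j$ large, independently of $E$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:correction}]
Take $s_0$ as in Lemma~\ref{l:s0} for $\cK$, and choose $0<\eta<1$ such that
\begin{equation}\label{e:eta}
3\eta s_0\,\tau(M)<1\quad\text{for all }M\in\cK.
\end{equation}
For a rational ample class $M_0$, let $\Omega(M_0)$ be the open set of classes $M$ such that $M-(1-\eta)M_0$ and $M_0-(1-\eta)M$ are both ample. This condition is symmetric in $M$ and $M_0$, so these sets cover $\Amp(W)$. Let $R_0$ be given by Lemma~\ref{l:approx}. For each $M\in\Omega(M_0)$, the divisor $R=(1-\eta)R_0$ has the following properties:
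\begin{equation}\label{e:good}
\mu^*M+R\text{ is nef},\qquad \ord_E(R)\ge(1-\eta)^3e_E(M)\text{ for all }E.
\end{equation}
For fixed $M$, these properties are preserved by pullback and by convex combinations. Cover $\cK$ with finitely many sets $\Omega(M_0)$, pull the corresponding divisors back to a common smooth model $W'$, and combine them with a smooth partition of unity. We obtain divisors $R(M)$ satisfying \eqref{e:good}.

Fix $M\in\cK$, and write $R=R(M)$ and $M'=\mu^*M+R$. This class is nef and big, and we show that it is polar. Put $t=\tau(M')$. We have $t\le\tau(M)$, since $K_{W'/W}$ and $R$ are effective. Write $K_{W'}\sim_\Q Z'-P'$, where $Z'$ and $P'$ are the divisors of zeros and poles. Choose $s>0$ such that $tsZ\ge\mu_*(Z'+tR)$, and then an effective $\mu$-exceptional divisor $V$ such that
\[
\Gamma=ts\,\mu^*Z+V-Z'-tR
\]
is effective. We have
\[
t\mu^*(M+sZ)+V\equiv\Theta(M')+P'+\Gamma.
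\]
Let $E\subset W'$ be a prime divisor with $a(E)>0$, so that $\ord_E(Z')=a(E)$ and $\ord_E(P')=0$. Applying (S2) to the left hand side and (S1) to the right hand side, we get
\[
t\sigma_E(M+sZ)+\ord_E(V)\le\sigma_E(\Theta(M'))+\ord_E(\Gamma).
\]
Using in turn the definition of $e_E$, then \eqref{e:good} with Lemma~\ref{l:s0}, and then the separation inequality \eqref{e:sep}, we find
\begin{align*}
\sigma_E(\Theta(M'))&\ge a(E)-t\bigl(e_E(M)-\ord_E(R)\bigr)\\
&\ge a(E)-3\eta s_0t\ord_E(Z)\\
&\ge(1-3\eta s_0t)\,a(E).
\end{align*}
This is positive by \eqref{e:eta}, so $E\notin\Sigma(M')$.
\end{proof}

\section{Generators and relations}\label{s:proofs}

\subsection{Filling a simplex}

\begin{proposition}\label{p:fill}
Let $Q\subset\cP$ be finite and nonempty. There exist a smooth model $W'$ and a smooth map $A\colon\Delta_Q\to\Amp(W')$ such that:
\begin{enumerate}
\item each class $A(b)$ is polar;
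\item if $b$ lies in the face spanned by a chain with largest element $\xi$, then $A(b)$ is below $\xi$;
\item if all elements of $Q$ have the same base field $L$, of transcendence degree $n-1$, then $\C(S(A(b)))=L$ for all $b$.
\end{enumerate}
These properties persist when a small constant class is added to $A$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:open} and the compactness of the faces, each of the three properties persists under small perturbations of a continuous map from $\Delta_Q$ to the nef and big classes. This gives the last assertion.

Choose a separated model $W$ dominating $X$ and all the $Y_\xi$ (Lemma~\ref{l:separated}). Its divisor of zeros $Z$ is exceptional over each $Y_\xi$. The map $b\mapsto M(b)$ of \eqref{e:Mb} satisfies (2) by Lemma~\ref{l:chain}. It satisfies (3) by \eqref{e:KMb} and Lemma~\ref{l:conic}, since in the situation of (3) the divisors exceptional over $Y_\xi$ miss the general fibre. Adding a small ample class, we get an affine map $M_1\colon\Delta_Q\to\Amp(W)$ satisfying (2) and (3).

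Apply Proposition~\ref{p:correction} to $\cK=M_1(\Delta_Q)$, and put
\[
M_2(b)=\mu^*M_1(b)+R(M_1(b)).
\]
These classes are nef, big and polar. Each component of $R(M_1(b))$ is either $\mu$-exceptional or a component of $Z$. If $b$ is as in (2), it is therefore not in $\Sigma(M_1(b))$, and Lemma~\ref{l:no_change} shows that $M_2$ satisfies (2). In the situation of (3), the class $K_{W'}+tM_2(b)$ is the sum of $\mu^*(K_W+tM_1(b))$ and of an effective divisor missing the general fibre. So $M_2$ satisfies (3), by Lemma~\ref{l:conic}. We obtain $A$ by adding a small ample class to $M_2$.
\end{proof}

\subsection{Contractibility}

We give a partially ordered set $\mathcal Q$ the topology whose open sets are the lower sets. A theorem of McCord \cite[Theorem 2]{McC} says that the map
\[
\min\colon|\mathcal Q|\to\mathcal Q,
\]
which sends the interior of each simplex to its least vertex, is a weak homotopy equivalence. If $\mathcal Q$ has a largest element $\xi$, it is contractible: the homotopy equal to the identity for times $t<1$ and to $\xi$ for $t=1$ is continuous.

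An ample class $M$ is below $\xi$ if and only if $\Phi(M)\le\xi$, and it is polar if and only if $\Phi(M)\in\cP$. So Lemma~\ref{l:open} says that $\Phi$ is a continuous map from the set of polar ample classes to $\cP$.

\begin{proof}[Proof of Theorem~\ref{t:contractible}]
By Proposition~\ref{p:correction} and Lemma~\ref{l:open}, some smooth model carries a nonempty open set of polar ample classes. Such a set contains a class lying in no proper rational subspace, and its image under $\Phi$ has rank $1$. So $\cP^{(1)}$ is nonempty.

Now let $0\le i\le r-2$, and let $f\colon\mathbb S^i\to|\cP^{(r)}|$ be a map from a sphere. We show that $f$ is null-homotopic. We may assume that $f$ is simplicial for some triangulation of $\mathbb S^i$. Its image lies in $|Q|$ for a finite set $Q\subset\cP^{(r)}$, and $f$ extends to a piecewise linear map $\bar f\colon\mathbb B^{i+1}\to\Delta_Q$ from the ball. Let $A$ be given by Proposition~\ref{p:fill}.

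The map $A\circ\bar f$ is Lipschitz and $i+1<r$. Its image therefore projects to a set of measure zero in the quotient of $N^1(W')$ by any subspace of codimension at least $r$. There are countably many rational subspaces. So, after adding a suitable small constant to $A$, the image of $A\circ\bar f$ meets no rational subspace of codimension at least $r$. By Proposition~\ref{p:Phi}, we get a continuous map
\[
\varphi=\Phi\circ A\circ\bar f\colon\mathbb B^{i+1}\to\cP^{(r)}.
\]

For each closed simplex $\delta$ of $\mathbb S^i$, let $\xi_\delta$ be the largest vertex of $f(\delta)$. By Proposition~\ref{p:fill}(2), both $\varphi$ and $\min\circ f$ send $\delta$ into $\{\xi\mid\xi\le\xi_\delta\}\subset\cP^{(r)}$. This set is contractible and increases with $\delta$. We can thus construct a homotopy between $\varphi|_{\mathbb S^i}$ and $\min\circ f$, sending each $\delta\times[0,1]$ into the corresponding set, by induction on $\dim\delta$. Hence $\min\circ f$ is null-homotopic, and so is $f$ by McCord's theorem.

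This proves that $|\cP^{(r)}|$ is $(r-2)$-connected. Every sphere in $|\cP|$ lies in $|\cP^{(r)}|$ for all large $r$. So all homotopy groups of $|\cP|$ vanish, and this complex is contractible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A volume preserving map $f\colon(X,D)\rat(X',D')$ between Mori fibred pairs defines two elements of rank $1$ of $\cP$, namely $X$ marked by the identity and $X'$ marked by $f^{-1}$. By Lemma~\ref{l:low_rank}, $|\cP^{(3)}|$ is the barycentric subdivision of a polygonal complex whose vertices are the polar Mori fibre spaces, whose edges are the volume preserving links, and whose faces are the volume preserving elementary relations. This complex is connected and simply connected, by Theorem~\ref{t:contractible}.

An edge path between the two vertices gives a factorisation of $f$. A relation between the generators gives a closed edge path, which determines it modulo the trivial relations. Up to backtracking, this path is a product of conjugates of boundaries of faces.
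\end{proof}

\begin{corollary}\label{c:connected}
Let $L\subset\C(X)$ have transcendence degree $n-1$, and let $\cP_L$ be the set of elements of $\cP$ with base field $L$. Then $\cP_L$ is a lower set, and $|\cP_L|$ is connected or empty.
\end{corollary}

\begin{proof}
A base field of transcendence degree $n-1$ is contained in no other base field, so $\cP_L$ is a lower set. Given distinct $\xi,\xi'\in\cP_L$, apply Proposition~\ref{p:fill} to $Q=\{\xi,\xi'\}$. Then $\Phi\circ A$ is a path in $\cP_L$ from an element $\le\xi$ to an element $\le\xi'$, and we conclude by McCord's theorem.
\end{proof}

\section{The Euclidean case}\label{s:euclid}

In this section $n\ge3$, $X=\P^n$, $\omega=dx_1\wedge dy$ with $dy=dx_2\wedge\dots\wedge dx_n$, and $G=\Bir(\P^n,(n+1)H_\infty)$. The group $J$ is the stabiliser of the subfield $L_0=\C(y)$. Its elements have the form \eqref{e:jonq}, because a M\"obius function of $x_1$ whose derivative does not depend on $x_1$ is affine.

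Let $\cH$ be the set of non-uniruled irreducible hypersurfaces of $\A^{n-1}$. The hyperplane at infinity and the exceptional divisors over $\P^{n-1}$ are uniruled. Hence each $g\in\Bir(\A^{n-1})$ permutes $\cH$, and $\Jac(g)$ is a unit along each element of $\cH$. In particular $J_k$ is a subgroup of $J$.

\subsection{Poles of large order}

\begin{lemma}\label{l:nonuniruled}
Let $Y/S$ be a central model, and let $S'\to S$ be a morphism from a normal projective variety, with $\C(S)\subset\C(S')\subset\C(X)$. Let $\Gamma\subset S'$ be a non-uniruled prime divisor. Then either $\Gamma$ dominates $S$, or $S'\to S$ is birational and $\Gamma$ is a divisor on $S$.
\end{lemma}

\begin{proof}
Let $\widetilde Y\to Y$ be a birational morphism that resolves $Y\rat S'$. As $Y$ is klt and $-K_Y$ is relatively ample, all fibres of $\widetilde Y\to S$ are rationally chain connected \cite[Theorem 1.2]{HM07}. They are also connected, and both properties pass to their images, the fibres of $S'\to S$.

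Assume that $\Gamma$ does not dominate $S$. It is then a component of the preimage of its image, and a general point $\gamma\in\Gamma$ lies on no other component. If the fibre through $\gamma$ were not a point, it would contain a rational curve through $\gamma$, and this curve would lie in $\Gamma$. So this fibre is a point, and $S'\to S$ is an isomorphism near $\gamma$.
\end{proof}

\begin{lemma}\label{l:k0}
There is an integer $k_0\ge0$, depending only on $n$, such that $a(E)\ge-k_0$ whenever $Y/S\in\cP$ and $E\subset Y$ is a prime divisor dominating $S$.
\end{lemma}

\begin{proof}
A general fibre $F$ of $Y/S$ is a terminal Fano variety of dimension at most $n$, and the divisor of poles restricts to a member of $|-K_F|$. These Fano varieties form a bounded family \cite[Theorem 1.1]{Birkar}. So they have projective embeddings in which the degree of $-K_F$ is bounded, and this bounds the coefficients of the members of $|-K_F|$.
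\end{proof}

Fix $k\ge k_0$. We say that $Y/S\in\cP$ is \emph{deep} if $\C(S)$ is in the orbit $G\cdot L_0$, and some prime divisor $E\subset Y$ with $a(E)<-k$ is sent onto a non-uniruled divisor of $S$. Let $\cS\subset\cP$ be the $G$-invariant set of elements that are not deep.

\begin{lemma}\label{l:lower}
The set $\cS$ is a lower set.
\end{lemma}

\begin{proof}
Let $Y'/S'\le Y/S$ in $\cP$, and assume that $Y'/S'$ is deep, with $E$ lying over $\Gamma\subset S'$. Then $E$ is a divisor on $Y$. By Lemma~\ref{l:k0} it does not dominate $S$, so neither does $\Gamma$. By Lemma~\ref{l:nonuniruled}, $\C(S)=\C(S')$ and $\Gamma$ is a divisor on $S$. So $Y/S$ is deep.
\end{proof}

For $\Gamma\in\cH$, let $\cO_\Gamma\subset L_0$ be its local ring, with maximal ideal $\mathfrak m_\Gamma$. Consider the space of polar parts
\[
\mathcal V=\bigoplus\nolimits_{\Gamma\in\cH}L_0/\mathfrak m_\Gamma^{-k}.
\]
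The map $L_0\to\mathcal V$ is surjective. Indeed, an element of $\cH$ is not a cylinder, so its equation involves $x_n$, and we can use partial fractions in $x_n$ over $\C(x_2,\dots,x_{n-1})$. The group $J$ acts on $L_0$ by moving the graphs $x_1=u(y)$. By the remarks at the beginning of the section, this induces a transitive action on $\mathcal V$, in which the stabiliser of $0$ is $J_k$.

Let $Y_0\to\P^n$ be the blowup of the point at infinity of the $x_1$-axis. The exceptional divisor is a double pole, so the $\P^1$-bundle $\xi_0=Y_0/\P^{n-1}$ belongs to $\cS\cap\cP_{L_0}$.

\begin{lemma}\label{l:c}
There is a $J$-equivariant map $c\colon\cS\cap\cP_{L_0}\to\mathcal V$, with $c(\xi_0)=0$, that takes the same value on comparable elements.
\end{lemma}

\begin{proof}
Fix $\Gamma\in\cH$. The $\P^1$-bundles over $\cO_\Gamma$ with generic fibre the $x_1$-line over $L_0$ correspond to the discs $u+v\cO_\Gamma\subset L_0$, where $v\neq0$, a coordinate on the bundle being $z=(x_1-u)/v$. Since $\omega=v\,dz\wedge dy$, the closed fibre $E$ satisfies $a(E)=\ord_\Gamma(v)$. An elementary transformation at a rational point of the closed fibre replaces a disc with a smaller or a larger one.

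Let $\xi=Y/S\in\cS\cap\cP_{L_0}$. By Lemma~\ref{l:nonuniruled}, $\Gamma$ is a divisor on $S$. As $Y$ is smooth in codimension two, its base change to $\cO_\Gamma$ is a regular conic bundle. It has the section $x_1=\infty$, so its closed fibre is either a projective line, or the union of two projective lines, each of which can be contracted. Hence the prime divisors of $Y$ over $\Gamma$ correspond to one disc or to two nested discs. As $\xi$ is not deep, these discs satisfy $\ord_\Gamma(v)\ge-k$. They therefore lie in a single class $c_\Gamma(\xi)\in L_0/\mathfrak m_\Gamma^{-k}$.

The models $Y$ and $Y_0$ coincide over a dense open subset of the base, so $c_\Gamma(\xi)=0$ for all but finitely many $\Gamma$. This defines an equivariant map $c$, with $c(\xi_0)=0$. If $\xi'\le\xi$, the divisors of $\xi'$ over $\Gamma$ are among those of $\xi$, so $c(\xi')=c(\xi)$.
\end{proof}

\subsection{The amalgamated product}

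\begin{proof}[Proof of Theorem~\ref{t:amalgam}]
The sets $\cS$ and $\cP_L$, for $L\in G\cdot L_0$, are lower sets that cover $\cP$. So $|\cP|$ is the union of the two subcomplexes $|\cS|$ and $\bigsqcup_L|\cP_L|$, and each $|\cP_L|$ is connected by Corollary~\ref{c:connected}. Let $\cT_0$ be the bipartite graph whose vertices are the components of $|\cS|$ and the fields $L\in G\cdot L_0$, and whose edges are the components of the complexes $|\cS\cap\cP_L|$. Since $|\cP|$ is contractible, the Mayer--Vietoris sequence shows that $\cT_0$ is a tree.

By Lemma~\ref{l:c}, $c$ is defined on the edges at $L_0$. Identify two such edges, together with their other endpoints, whenever $c$ takes the same value on them, and make all the $G$-translates of these identifications. The resulting graph $\cT$ is again a tree. Indeed, two identified vertices are joined in $\cT_0$ by a path whose image in $\cT$ is a succession of backtracks. So every loop of $\cT$ is homotopic to the image of a loop of $\cT_0$.

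The edges of $\cT$ at $L_0$ are in $J$-equivariant bijection with $\mathcal V\simeq J/J_k$. Hence $G$ acts on $\cT$ with one orbit of edges and two orbits of vertices. Let $G_k$ be the stabiliser of the second endpoint of the edge containing $\xi_0$. By \cite[I.4.1]{Serre}, we have $G=G_k*_{J_k}J$.

The variety $Y_0$ is Fano, and the central model $Y_0/\mathrm{pt}\in\cS$ lies above both $\xi_0$ and $\P^n/\mathrm{pt}$. So $G_k$ contains the stabiliser of $\P^n/\mathrm{pt}$, which is the affine group. Thus $G_k\neq J_k$. We also have $J\neq J_k$, because $\cH$ is nonempty.

Denote the subgroups of Jacobian $1$ by a superscript. The Jacobian maps $J_k$ onto $\C^*$, so $G^1$ is also transitive on the edges of $\cT$, and $G^1=G^1_k*_{J_k^1}J^1$. It remains to find a surjective homomorphism from $J^1$ to an infinite-dimensional vector space that vanishes on $J_k^1$, as it then extends by zero on $G_k^1$.

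Let $\Gamma_0\subset\P^{n-1}$ be a smooth hypersurface of degree $n+1$ preserved by no nontrivial linear map. Consider the rational volume forms with at most a simple pole along $\Gamma_0$ and no pole along any other prime divisor over $\P^{n-1}$. As the pair $(\P^{n-1},\Gamma_0)$ is canonical, they form the space $H^0(K_{\P^{n-1}}+\Gamma_0)\simeq H^0(\cO(1))$. A birational map fixing $\Gamma_0\in\cH$ preserves this space, so it is linear, hence trivial.

Let $V_0$ be the quotient of the space of rational volume forms on $\A^{n-1}$ by those with a pole of order at most $k$ along $\Gamma_0$. It has infinite dimension. For $f\in J^1$ written as in \eqref{e:jonq}, put $\theta(f)=f^*(x_1dy)-x_1dy=u\,dy$, and
\[
\psi(f)=\sum\nolimits_{h\in\Bir(\A^{n-1})}h^*\theta(f)\in V_0.
\]
The hypersurfaces $h(\Gamma_0)$ are pairwise distinct, so only finitely many terms are nonzero. We have $\theta(f_1f_2)=g_2^*\theta(f_1)+\theta(f_2)$, where $g_2$ is the map induced by $f_2$ on the base, so $\psi$ is a homomorphism. It vanishes on $J_k^1$. It is surjective, since we can choose $u$ with any given class in $L_0/\mathfrak m_{\Gamma_0}^{-k}$ and with class zero in the other summands of $\mathcal V$.
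\end{proof}

\end{document}
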